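\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem*{q}{Question}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[$\Lambda(p)$ sets with every critical exponent up to one]{$\Lambda(p)$ Sets with Every Critical Exponent up to One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $0<\alpha\leq 1$ there is a set of integers that is a $\Lambda(p)$ set for all $p<\alpha$ but is not a $\Lambda(\alpha)$ set. In particular, Rudin's classes $\Lambda(p)$ are pairwise distinct for $0<p\leq 1$, as they are for $p>2$ by Bourgain's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a set of characters of a compact abelian group with normalised Haar measure. An $E$-polynomial is a trigonometric polynomial whose spectrum lies in $E$. For $0<p<\infty$, we say that $E$ is a $\Lambda(p)$ set if there is $C>0$ such that
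$$\|f\|_p\leq C\|f\|_{p/2}$$
for every $E$-polynomial $f$. By H\"older's inequality, $p/2$ may be replaced by any exponent in $(0,p)$, and a $\Lambda(p)$ set is a $\Lambda(r)$ set for every $r<p$. The supremum of the exponents $p$ for which $E$ is a $\Lambda(p)$ set is called the critical exponent of $E$.

We write $\T=\mathbb{R}/\Z$ and $e(x)=\exp(2\pi i x)$. Our result concerns subsets of $\Z$, the dual of $\T$, but most of the work takes place on the infinite torus $\T^\infty$. Its characters are the functions $e(\xi\cdot x)$, where $\xi$ belongs to the group $\Z^{(\infty)}$ of finitely supported sequences of integers.

Rudin \cite{Rudin} introduced $\Lambda(p)$ sets in 1960 and asked whether different exponents give different classes. For every even integer $p\geq 4$, he constructed a $\Lambda(p)$ set of integers with critical exponent $p$. Bourgain \cite{Bourgain} did the same for every $p>2$ by selecting frequencies at random. For other proofs, see \cite{Talagrand,BIK}.

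The situation below $2$ is different. Using Rosenthal's work on subspaces of $L^p$ \cite{Rosenthal}, Bachelis and Ebenstein \cite{BE} showed that for $1\leq p<2$ every $\Lambda(p)$ set is a $\Lambda(p+\varepsilon)$ set for some $\varepsilon>0$. Hare \cite{Hare} extended this to $0<p<1$. Hence a critical exponent in $(0,2)$ is never attained. These theorems do not say whether such an exponent can occur, so they leave the following part of Rudin's problem.

\begin{q}
Which numbers in $(0,2)$ are critical exponents of sets of integers? In particular, are the classes $\Lambda(p)$, $0<p<2$, distinct?
\end{q}

We know of no published example with critical exponent in $(0,2)$. The usual arithmetic obstructions do not separate the classes, because no $\Lambda(p)$ set, however small $p$ is, contains parallelepipeds of arbitrarily large dimension \cite{HareArith}. We answer the question in the whole range $(0,1]$.

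\begin{theo}\label{thm:main}
There is $\beta>1$ with the following property. For every $0<\alpha<\beta$, and in particular for every $0<\alpha\leq1$, there is a set $E\subset\Z$ that is a $\Lambda(p)$ set if and only if $p<\alpha$.
\end{theo}

Thus, whenever $0<p\leq 1$ and $q>p$, some $\Lambda(p)$ set of integers is not a $\Lambda(q)$ set. Taking $\alpha=1$ gives a set that is $\Lambda(p)$ for every $p<1$ but is not $\Lambda(1)$.

The number $\beta$ is the critical exponent of one auxiliary set $B$, obtained by periodising a tensor power. We only show that $1.001\leq\beta<2$, and we make no claim about $\alpha\geq\beta$. The main point of the proof is that the exponent can then be lowered to any prescribed value, without knowing $\beta$. On $B$-polynomials, a Fourier multiplier with values $\pm1$ can change the $L^1$ norm by a large factor, whose size is determined by $\beta$. We add a variable $y$ and choose the spectrum so that certain translations in $y$ are tied to such multipliers. The critical exponent is then set by the balance between this factor and the expansion of the translations.

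The principle that local linear relations and expansion force a function to be spread out has been used for subspaces of $\ell_p^N$, $1\leq p\leq 2$, by Guruswami, Lee and Razborov \cite{GLR} and by Guruswami, Manohar and Mosheiff \cite{GMM}. Their subspaces are not required to be spanned by characters. Our expanding translations are chosen at random, as in the theorem of Alon and Roichman \cite{AR}. The use of translates of one function to produce almost disjointly supported functions goes back to \cite{BE,Hare}.

\section{Proof of Theorem \ref{thm:main}}

We will repeatedly use the von Bahr--Esseen inequality for pairwise independent variables (see \cite{CBS}). If the $X_v$ are pairwise independent and have mean zero, then
\begin{equation}\label{eq:vBE}
\E\Big|\sum_v X_v\Big|^r\leq 2^r\sum_v\E|X_v|^r,\qquad 0<r\leq 2.
\end{equation}
For $r\leq1$ this is clear. For $1\leq r\leq2$, consider the map $(Y_v)\mapsto\sum_v(Y_v-\E Y_v)$, where each $Y_v$ is a function of $X_v$. It has norm at most $2$ from $\ell^1(L^1)$ to $L^1$ and at most $1$ from $\ell^2(L^2)$ to $L^2$, so \eqref{eq:vBE} follows from the Riesz--Thorin theorem. The infinite sums to which we apply it converge uniformly.

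Suppose for now that we have a set $B\subset\Z^{(\infty)}$ with the following properties.
\begin{itemize}
\item[(B1)] The critical exponent $\beta$ of $B$ satisfies $1<\beta<2$.
\item[(B2)] There is $x^\circ\in\T^\infty$ such that $e(\xi\cdot x^\circ)=-1$ for all $\xi\in B$. In particular, $0\notin B$.
\item[(B3)] On $X=(\T^\infty)^{\mathbb N}$, with variables $x_1,x_2,\ldots\in\T^\infty$, the set $B^*$ of all characters $e(\xi\cdot x_k)$, $\xi\in B$, $k\geq1$, also has critical exponent $\beta$.
\end{itemize}
Such a set is constructed in Step 7. Fix $0<\alpha<\beta$.

\step{Step 1: A function of two variables.}
Fix $\sigma,\rho\in C^\infty(\T)$ as follows. The function $\sigma$ has mean $0$, equals $1$ on $[-1/8,1/8]$ and equals $-1$ on $[3/8,5/8]$. The function $\rho$ has mean $1$ and is supported in $[-1/16,1/16]$. Fix also smooth functions $\chi_0,\chi_1:\mathbb R\to[0,1]$ supported in $(-1/2,1/2)$, with $\chi_0\not\equiv0$ and $\chi_1=1$ on the support of $\chi_0$.

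Let $M$ be a power of $2$ and let $\epsilon_0,\ldots,\epsilon_{M-1}$ be the Rudin--Shapiro signs \cite{RS}, so that $|\sum_{n=0}^{M-1}\epsilon_ne(nz)|\leq\sqrt{2M}$ for all $z$. Extend them periodically to $n\in\Z$. For $\omega,z\in\T$, define
$$u(z)=\sum_{n\in\Z}\epsilon_n\chi_1(Mz-n),\qquad b(z)=\sum_{n\in\Z}\chi_0(Mz-n),$$
$$g(\omega,z)=b(z)\bigl(u(z)-\sigma(\omega)\bigr).$$
Since $|\widehat u(v)|\leq\sqrt{2/M}\,|\widehat{\chi_1}(v/M)|$, we have
\begin{equation}\label{eq:u}
\|u\|_\infty\leq1,\qquad\|\widehat u\|_1\leq C\sqrt M.
\end{equation}
In the same way $\|\widehat{ub}\|_\infty\leq C/\sqrt M$, while $\|\widehat{ub}\|_2=\|\chi_0\|_{L^2(\mathbb R)}$. Also $\|\widehat b\|_1=\sum_n|\widehat{\chi_0}(n)|$. Now $\widehat g(0,\cdot)=\widehat{ub}$, and $\widehat g(j,\cdot)=-\widehat\sigma(j)\widehat b$ for $j\neq0$. Hence, for $1\leq r\leq2$,
\begin{equation}\label{eq:g}
\|\widehat g(0,\cdot)\|_r\geq cM^{1/r-1/2},\qquad\|\widehat g(j,\cdot)\|_r\leq C|\widehat\sigma(j)|\quad(j\neq0),
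\end{equation}
with constants independent of $M$ and $r$.

Suppose that $g(\omega',z)\neq0$ and $|\omega-\omega'|\leq1/16$. Then $u(z)=\pm1$ and $\sigma(\omega')\neq u(z)$. It follows that $\rho(\omega)=0$ if $u(z)=1$, and that $\rho(\omega+1/2)=0$ if $u(z)=-1$. In both cases,
\begin{equation}\label{eq:relation}
\sum_{j\text{ even}}\widehat\rho(j)e(j\omega)+u(z)\sum_{j\text{ odd}}\widehat\rho(j)e(j\omega)=0.
\end{equation}

\step{Step 2: A criterion for $\Lambda(p)$.}
Let $1\leq r<\beta$ and $0<p\leq r$. Let $Y$ be a countable product of circles, let $S\subset\widehat Y\times B^*$, and let $\mu$ be a probability measure on $Y\times X$. Assume that \eqref{eq:relation} holds with $(\omega,z)=(\gamma\cdot s,\xi\cdot t)$ for every $(\gamma,\xi)\in S$ and $\mu$-almost every $(s,t)$. We claim that there is $c(p)>0$, independent of $M$, such that $S$ is a $\Lambda(p)$ set whenever
\begin{equation}\label{eq:gap}
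\varepsilon:=\sup_{\gamma\neq0}\Big|\int e(\gamma\cdot s)\,d\mu(s,t)\Big|\leq c(p)M^{-(1/r-1/2)p/2}.
\end{equation}

For $t\in X$, the operator $U_tF=\sum_v\widehat u(v)F(\cdot+vt)$ has multiplier $u(\xi\cdot t)$. By \eqref{eq:u} and interpolation between $L^1$ and $L^2$, its norm on $L^r(X)$ is at most $K=CM^{1/r-1/2}$, where we take $C\geq1$. Let $f$ be an $S$-polynomial. Since $\widehat\rho(0)=1$, relation \eqref{eq:relation} says that for $\mu$-almost every $(s,t)$,
$$f(y,\cdot)=-\sum_{j\neq0\text{ even}}\widehat\rho(j)f(y+js,\cdot)-\sum_{j\text{ odd}}\widehat\rho(j)U_tf(y+js,\cdot).$$
Put $H(y)=\|f(y,\cdot)\|_r^{p/2}$. As $p/2\leq1$, we obtain
$$H(y)\leq K^{p/2}\sum_{j\neq0}|\widehat\rho(j)|^{p/2}\int H(y+js)\,d\mu(s,t).$$
The group $\widehat Y$ has no torsion, so Parseval's identity shows that each integral has $L^2(Y)$ norm at most $\|H\|_1+\varepsilon\|H\|_2$. The sum $\sum_j|\widehat\rho(j)|^{p/2}$ is finite. If $c(p)$ is small enough, the terms containing $\varepsilon$ therefore contribute at most $\frac12\|H\|_2$, and we get $\|H\|_2\leq C'\|H\|_1$ with $C'$ independent of $f$. Since $p\leq r$ and $B^*$ is a $\Lambda(r)$ set,
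$$\|f\|_p^{p/2}\leq\|H\|_2\leq C'\|H\|_1\leq C''\|f\|_{p/2}^{p/2},$$
which proves the claim.

\step{Step 3: Choice of parameters.}
Put $\nu=1/\beta-1/2>0$. For $l\geq1$, let
$$\theta_l=\frac1{l+3},\qquad p_l=\alpha(1-3\theta_l),\qquad\kappa_l=\alpha\nu(1-2\theta_l).$$
Then $p_l$ increases from $\alpha/4$ to $\alpha$. Choose $r_l\in(\max\{1,\alpha\},\beta)$ so close to $\beta$ that $p_l(1/r_l-1/2)<\kappa_l$.

Let $g_l$ be the function of Step 1 with $M=M_l$. For $1\leq r\leq\beta$, let $w_{l,r}$ be the probability distribution on $\Z$ that is proportional to $\|\widehat{g_l}(j,\cdot)\|_r^\alpha$. By \eqref{eq:g},
$$w_{l,r}(j)\leq\bigl(C|\widehat\sigma(j)|M_l^{-\nu}\bigr)^\alpha,\qquad j\neq0.$$
Since $\kappa_l<\alpha\nu(1-\theta_l)$, we can fix $M_l$ so large that
\begin{equation}\label{eq:M1}
4M_l^{-\kappa_l/2}\leq c(p_l)M_l^{-(1/r_l-1/2)p_l/2}
\end{equation}
and, for all $1\leq r\leq\beta$,
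$$\sum_{j\neq0}w_{l,r}(j)^{1-\theta_l}\leq2^{-l-4}\theta_lM_l^{-\kappa_l}.$$
The function $\theta\mapsto\sum_jw_{l,r}(j)^{1-\theta}$ is convex and equals $1$ at $\theta=0$, and its term with $j=0$ is at most $1$. Hence
\begin{equation}\label{eq:M2}
\sum_{j\in\Z}w_{l,r}(j)^{1-\theta}\leq1+2^{-l-4}\theta M_l^{-\kappa_l},\qquad0<\theta\leq\theta_l,\quad1\leq r\leq\beta.
\end{equation}

\step{Step 4: A concentrated polynomial.}
Fix $k\geq1$ and put $\theta=\theta_k$. We will construct a polynomial on $\T\times\T^\infty$ whose spectrum satisfies the conditions of Step 2 for each of $p_1,\ldots,p_k$, and whose $L^\alpha$ norm is concentrated on a small set.

For a large real number $L$, let $I$ be a disjoint union of sets $I_1,\ldots,I_k$ with
$$|I_l|=\lceil M_l^{\kappa_l}\log L\rceil\leq2M_l^{\kappa_l}\log L.$$
For $j,v\in\Z^I$, set
$$c_j(v)=\prod_{l=1}^k\prod_{i\in I_l}\widehat{g_l}(j_i,v_i).$$
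For each $l$, every sequence $\widehat{g_l}(j_i,\cdot)$ is a multiple of one of two fixed sequences. So there is $A_1>0$, independent of $L$ and $j$, such that $\|c_j\|_1\leq L^{A_1}\|c_j\|_2$. Put
$$r_0=\frac{\max\{1,\alpha\}+\beta}2,\qquad A_2=\frac{A_1+1}{r_0-1},\qquad A=A_1+3A_2+1,$$
and choose $r_0\leq r<\beta<r'$ so close together that
\begin{equation}\label{eq:rr}
\alpha A(r'/r-1)\leq\theta/32.
\end{equation}

There are arbitrarily large $\lambda$ for which some $B$-polynomial $\psi$ satisfies
$$\|\psi\|_r=1,\qquad|T|\geq\lambda^{-r'},\quad\text{where }T=\{|\psi|>\lambda\}.$$
Otherwise the $B$-polynomials with $\|\psi\|_r=1$ would be bounded in $L^q$ for $\beta<q<r'$, contrary to (B1). Take such $\lambda$ and $\psi$, and define $L$ by $\lambda=L^A$. For the rest of this step, constants do not depend on $L$ or $\psi$, and limits are taken as $L\to\infty$.

Let $a_j=\|c_j\|_r$ and $Z=\sum_ja_j^\alpha$. The probability distribution $w(j)=a_j^\alpha/Z$ on $\Z^I$ is a product of the distributions $w_{l,r}$. Thus \eqref{eq:M2} gives $\sum_jw(j)^{1-\theta}\leq L^{\theta/8}$. For the set $J=\{j:w(j)\geq L^{-1/4}\}$, it follows that
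\begin{equation}\label{eq:J}
|J|\leq L^{1/4},\qquad\sum_{j\notin J}a_j^\alpha\leq L^{-\theta/8}Z.
\end{equation}

Choose $s_i\in\T$ and $t_i\in\T^\infty$, $i\in I$, independently and uniformly, and write $j\cdot s=\sum_ij_is_i$ and $v\cdot t=\sum_iv_it_i$. If $y\in\T$ and $x\in\T^\infty$ are further independent uniform variables, then the points $y+j\cdot s$, $j\in\Z^I$, are uniform and pairwise independent. So are the points $x+v\cdot t$, $v\in\Z^I$. Define the $B$-polynomials
$$F_j(x)=\sum_{v\in\Z^I}c_j(v)\psi(x+v\cdot t).$$
Since $\psi$ has mean zero and $\alpha<r$, inequality \eqref{eq:vBE} gives
\begin{equation}\label{eq:upper}
\E\|F_j\|_\alpha^\alpha\leq\bigl(\E\|F_j\|_r^r\bigr)^{\alpha/r}\leq(2a_j)^\alpha.
\end{equation}

We next show that this is almost sharp for $j\in J$. Let $V_j=\{v:|c_j(v)|\geq L^{-A_2}a_j\}$. Then $|V_j|\leq L^{2A_2}$, and since $\|c_j\|_1\leq L^{A_1}a_j$,
$$\sum_{v\notin V_j}|c_j(v)|^r\leq L^{A_1-(r-1)A_2}a_j^r\leq a_j^r/2.$$
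For $v\in V_j$, let $T_{j,v}$ be the set of those $x\in T-v\cdot t$ for which
$$\sum_{v'\neq v}|c_j(v')\psi(x+v'\cdot t)|\leq|c_j(v)|\lambda/2.$$
On $T_{j,v}$, the term of $F_j$ with index $v$ is strictly the largest in modulus, and $|F_j|\geq|c_j(v)|\lambda/2$. In particular, these sets are disjoint for fixed $j$. By pairwise independence, Markov's inequality and $\|\psi\|_1\leq1$,
$$\E\bigl(|T|-|T_{j,v}|\bigr)\leq\frac{2\|c_j\|_1}{|c_j(v)|\lambda}|T|\leq2L^{A_1+A_2-A}|T|.$$
There are at most $L^{1/4+2A_2}$ pairs $(j,v)$ with $j\in J$ and $v\in V_j$. With probability at least $1-4L^{-3/4}$, we therefore have $|T_{j,v}|\geq|T|/2$ for all of them. In that case $\|F_j\|_r^r\geq2^{-r-2}\lambda^{r-r'}a_j^r$ for every $j\in J$. As $B$ is a $\Lambda(r)$ set, \eqref{eq:rr} then yields
\begin{equation}\label{eq:lower}
\|F_j\|_\alpha^\alpha\geq cL^{-\theta/32}a_j^\alpha,\qquad j\in J.
\end{equation}

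Fix a smooth odd function $\chi\not\equiv0$ supported in $[-1,1]$, and let
$$D(y)=\sum_{\gamma\in\Z}\chi(\gamma/L)e(\gamma y),\qquad D_0=D\,\mathbf 1_{\{|y|\leq L^{-3/4}\}}.$$
Both functions are odd, so they have mean zero. By Poisson summation, $D(y)=L\widehat\chi(-Ly)+O(L^{-N})$ on $[-1/2,1/2]$ for every $N$. Thus, for large $L$,
\begin{equation}\label{eq:D}
\|D-D_0\|_\alpha^\alpha\leq L^{-1}\|D_0\|_\alpha^\alpha.
\end{equation}
Our polynomial is
$$f(y,x)=\sum_{j\in\Z^I}D(y+j\cdot s)F_j(x),$$
and its Fourier coefficients are
\begin{equation}\label{eq:fhat}
\widehat f(\gamma,\xi)=\chi(\gamma/L)\,\widehat\psi(\xi)\prod_{l=1}^k\prod_{i\in I_l}g_l(\gamma s_i,\xi\cdot t_i).
\end{equation}

Write $f=f'+f''$, where $f'(y,x)=\sum_{j\in J}D_0(y+j\cdot s)F_j(x)$. By \eqref{eq:J}, $f'$ is supported on a set of measure at most $2L^{-1/2}$. The arcs $\{y:|y+j\cdot s|\leq L^{-3/4}\}$, $j\in J$, are disjoint with probability at least $1-4L^{-1/4}$. So \eqref{eq:J} and \eqref{eq:lower} show that, with probability tending to $1$,
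$$\|f'\|_\alpha^\alpha\geq cL^{-\theta/32}Z\|D_0\|_\alpha^\alpha.$$
For $f''$, apply \eqref{eq:vBE} in the variables $(y,s)$ with $(x,t)$ fixed. Together with \eqref{eq:J}, \eqref{eq:upper} and \eqref{eq:D}, this gives
$$\E\|f''\|_\alpha^\alpha\leq4^\alpha Z\bigl(\|D-D_0\|_\alpha^\alpha+L^{-\theta/8}\|D\|_\alpha^\alpha\bigr)\leq CL^{-\theta/8}Z\|D_0\|_\alpha^\alpha.$$
By Markov's inequality, $\|f''\|_\alpha^\alpha\leq L^{-\theta/32}\|f'\|_\alpha^\alpha$ with probability tending to $1$. H\"older's inequality gives $\|f'\|_{\alpha/2}\leq(2L^{-1/2})^{1/\alpha}\|f'\|_\alpha$. Hence, with probability tending to $1$,
\begin{equation}\label{eq:bad}
\|f\|_\alpha>k\|f\|_{\alpha/2}.
\end{equation}

For fixed $l\leq k$ and $\gamma\neq0$, Hoeffding's inequality shows that the estimate
\begin{equation}\label{eq:AR}
\Big|\frac1{|I_l|}\sum_{i\in I_l}e(\gamma s_i)\Big|\leq4M_l^{-\kappa_l/2}
\end{equation}
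fails with probability at most $4L^{-4}$. Choose $L$ large and fix $s,t$ such that \eqref{eq:bad} holds and \eqref{eq:AR} holds for all $l\leq k$ and $0<|\gamma|\leq L^2$. Let $S_k\subset\Z\times B$ be the spectrum of the resulting polynomial $f$.

For $l\leq k$, let $\mu_{k,l}$ be the distribution of $(s_i+\zeta,t_i)$, where $i\in I_l$ and $\zeta\in[-\frac1{16L},\frac1{16L}]$ are independent and uniform. If $|\gamma|>L^2$, then $|\E e(\gamma\zeta)|\leq3/L$. So, with $L$ large enough,
\begin{equation}\label{eq:mu}
\Big|\int e(\gamma s)\,d\mu_{k,l}(s,t)\Big|\leq4M_l^{-\kappa_l/2}\qquad\text{for all }\gamma\in\Z\setminus\{0\}.
\end{equation}
If $(\gamma,\xi)\in S_k$ and $i\in I_l$, then \eqref{eq:fhat} shows that $g_l(\gamma s_i,\xi\cdot t_i)\neq0$ and $|\gamma\zeta|\leq1/16$. Therefore \eqref{eq:relation}, with $M=M_l$, holds at $(\gamma s,\xi\cdot t)$ for $\mu_{k,l}$-almost every $(s,t)$.

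\step{Step 5: The union.}
Give each $S_k$ its own variables $(y_k,x_k)$, and let $S=\bigcup_{k\geq1}S_k$. By \eqref{eq:bad}, $S$ is not a $\Lambda(\alpha)$ set.

Fix $l$. We apply Step 2 to $\bigcup_{k\geq l}S_k$, with $p=p_l$, $r=r_l$, $M=M_l$, with $Y$ the torus of the variables $y_k$, $k\geq l$, and with $\mu=\bigotimes_{k\geq l}\mu_{k,l}$. The unused components of $t$ are set equal to $0$. Every frequency involves the variables of only one $S_k$, so \eqref{eq:relation} holds. Condition \eqref{eq:gap} follows from \eqref{eq:M1} and \eqref{eq:mu}. Thus $\bigcup_{k\geq l}S_k$ is a $\Lambda(p_l)$ set.

Write an arbitrary $S$-polynomial as $f=f_-+f_+$, where $f_-$ has spectrum in the finite set $\bigcup_{k<l}S_k$ and $f_+$ has spectrum in $\bigcup_{k\geq l}S_k$. By (B2), $f_--f_+$ is a translate of $f$, so $\|f_\pm\|_{p_l/2}\leq C\|f\|_{p_l/2}$. It follows that $S$ is a $\Lambda(p_l)$ set. Since $p_l\to\alpha$, the set $S$ is $\Lambda(p)$ exactly when $p<\alpha$.

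\step{Step 6: Transfer to the integers.}
We choose finite sets $E_k\subset\Z$ inductively. Since $S_k$ is finite, we may regard it as a subset of $\Z^d$ for some $d$. Consider the finite-dimensional space of functions
$$\Phi(y,x)=\phi_1(y)+\phi_2(x),\qquad(y,x)\in\T\times\T^d,$$
where $\phi_1$ has spectrum in $\{0\}\cup E_1\cup\dots\cup E_{k-1}$ and $\phi_2$ has spectrum in $S_k$. The functions $|\Phi|^p$, with $\|\Phi\|_2=1$ and $\alpha/8\leq p\leq\alpha$, form a compact subset of $C(\T^{d+1})$, and their integrals are bounded away from zero.

For $N=(R,R^2,\ldots,R^d)$, the distribution of $(y,Ny)$ tends weakly to Haar measure as the integer $R$ tends to infinity. We can therefore choose $R$ so that
$$\exp(-2^{-k})\,\|\Phi\|_p^p\leq\int_\T|\Phi(y,Ny)|^p\,dy\leq\exp(2^{-k})\,\|\Phi\|_p^p$$
for all such $\Phi$ and $p$. Put $E_k=\{\xi\cdot N:\xi\in S_k\}$ and $E=\bigcup_kE_k$.

In an $S$-polynomial, make these substitutions for $k=1,2,\ldots$ in turn. At each stage, freeze the variables of the later sets, which then contribute only a constant. This maps the $S$-polynomials onto the $E$-polynomials, and for $\alpha/8\leq p\leq\alpha$ it changes $\|f\|_p^p$ by a factor between $\exp(-1)$ and $\exp(1)$. This range contains $p_l$, $p_l/2$, $\alpha$ and $\alpha/2$. Hence $E$ is a $\Lambda(p)$ set exactly when $p<\alpha$.

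\step{Step 7: The set $B$.}
It remains to construct a set with properties (B1)--(B3). We use the complex variables $z_i=e(x_i)$. Let
$$G(z)=\frac1{\sqrt{12}}\Big(1-\frac z{\sqrt2}\Big)^{-2}.$$
The numbers $|\widehat G(j)|^2=(j+1)^22^{-j}/12$, $j\geq0$, form a probability distribution with mean $10/3$ and largest term $3/16$. The Fourier coefficients of $|G|^2$ are $2^{-|j|/2}(1+|j|/3)$. Expanding the logarithm, we find
$$\int_\T|G|^2\log|G|^2=-\log12+4\sum_{j\geq1}2^{-j}\Big(\frac1j+\frac13\Big)=\log\frac43+\frac43>\log5,$$
because $\exp(4/3)=3.79\ldots>15/4$. The left-hand side is minus the derivative of $\log\|G\|_q$ with respect to $1/q$ at $q=2$. We may thus fix $1<q<2$ such that
$$\eta:=5^{1/q-1/2}\|G\|_q<1.$$

Let $n$ be large. By the law of large numbers, there is an integer $d_n\in[n,3.34n]$ such that the homogeneous part $P$ of degree $d_n$ of $G(z_1)\cdots G(z_n)$ satisfies $\|P\|_2^2\geq1/(3n)$. We also have
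$$\|P\|_q\leq\|G\|_q^n,\qquad|\widehat P(\xi)|^2\leq(3/16)^n.$$
Take a prime $Q\in[5^n,2\cdot5^n]$ and a uniformly distributed $t\in(Q^{-1}\Z/\Z)^n$. Let
$$\Gamma_n=\{\xi\in\Z^n:e(\xi\cdot t)=1\},\qquad P_n(x)=\frac1Q\sum_{a=0}^{Q-1}P(x+at)=\sum_{\xi\in\Gamma_n}\widehat P(\xi)e(\xi\cdot x).$$
We need three estimates.

The first is the Gilbert--Varshamov argument. Since $\sum_{j\in\Z}\exp(-|j|)=\coth(1/2)$, the number of $\xi\in\Z^n$ with $\|\xi\|_1\leq0.836n$ is at most
$$\bigl(\exp(0.836)\coth(1/2)\bigr)^n\leq4.995^n.$$
Each nonzero one lies in $\Gamma_n$ with probability $1/Q$. So, with probability tending to $1$,
\begin{equation}\label{eq:distance}
\|\xi\|_1>0.836n\qquad\text{for all }\xi\in\Gamma_n\setminus\{0\}.
\end{equation}

Second, two distinct frequencies of $P$ are linearly independent modulo $Q$, because their entries are nonnegative and have the same sum $d_n\in(0,Q)$. Hence $\|P_n\|_2^2$ has mean $\|P\|_2^2/Q$ and variance at most $(3/16)^n\|P\|_2^2/Q$. Since $nQ(3/16)^n\to0$, Chebyshev's inequality gives $\|P_n\|_2^2\geq1/(6nQ)$ with probability tending to $1$.

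Third, let $t'$ be an independent copy of $t$. For fixed $x$, the variables $P(x+t'+at)$, $0\leq a<Q$, are pairwise independent and have mean zero. Applying \eqref{eq:vBE} and integrating in $x$, we get $\E\|P_n\|_q^q\leq2^qQ^{1-q}\|P\|_q^q$. Thus $\|P_n\|_q\leq4Q^{1/q-1}\|G\|_q^n$ with probability at least $1/2$.

For every $n\geq n_0$ we can therefore fix $t$ such that \eqref{eq:distance} holds, $P_n\neq0$, and
\begin{equation}\label{eq:Pn}
\|P_n\|_q\leq C\sqrt n\,\eta^n\|P_n\|_2.
\end{equation}
Let $B_n$ be the spectrum of $P_n$. Let $B$ be the union of countably infinitely many copies of each $B_n$, $n\geq n_0$, with every copy placed in its own variables. Then (B3) holds because $B^*$ is $B$ up to a relabelling of the variables. Property (B2) holds if $x^\circ_i=1/(2d_n)$ for the variables of each copy of $B_n$.

To see that $\beta<2$, note that $|B_n|\leq2^{n+d_n}$, so $\|P_n\|_\infty\leq2^{3n}\|P_n\|_2$. For $q<q'<2$, H\"older's inequality gives
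$$\|P_n\|_{q'}\geq2^{-3n(2-q')/q'}\|P_n\|_2.$$
If $q'$ is close enough to $2$, then \eqref{eq:Pn} shows that $\|P_n\|_{q'}/\|P_n\|_q\to\infty$. Hence $\beta\leq q'<2$.

To see that $\beta>1$, put $p=1.001$ and let $f$ be a $B$-polynomial. Set $\tau_i=1/d_n$ if $z_i$ belongs to a copy of $B_n$. Then $f$ is holomorphic and, by homogeneity,
\begin{equation}\label{eq:Euler}
\sum_i\tau_iz_i\partial_if=f.
\end{equation}
For $\varepsilon>0$, let $H=(|f|^2+\varepsilon)^{p/4}$. We use the computation behind the Hardy--Stein identity. As a function of one variable $z_i$ in the unit disc $\mathbb D$,
$$\Delta(H^2)=(|f|^2+\varepsilon)^{p/2-2}|\partial_if|^2\bigl(p^2|f|^2+2p\varepsilon\bigr)\geq4|\nabla H|^2.$$
By the Dirichlet principle, every smooth function $h$ on $\overline{\mathbb D}$ satisfies
$$\sum_{j\in\Z}|j||\widehat h(j)|^2\leq\frac1{2\pi}\int_{\mathbb D}|\nabla h|^2\,dA,$$
where $\widehat h$ refers to the boundary values. Apply this to $H$ in the variable $z_i$, use Green's formula, and integrate in the remaining variables. This gives
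$$\sum_\xi|\xi_i||\widehat H(\xi)|^2\leq\frac p4\int_{\T^\infty}(|f|^2+\varepsilon)^{p/2-1}\operatorname{Re}\bigl(\overline f\,z_i\partial_if\bigr).$$
Multiplying by $\tau_i$ and summing, we obtain from \eqref{eq:Euler} that
$$\sum_\xi\Big(\sum_i\tau_i|\xi_i|\Big)|\widehat H(\xi)|^2\leq\frac p4\|H\|_2^2.$$
Both $f$ and $H$ are unchanged if the variables of one copy of $B_n$ are translated by the corresponding $t$. So every frequency of $H$, restricted to these variables, lies in $\Gamma_n$. By \eqref{eq:distance}, every nonzero frequency of $H$ satisfies $\sum_i\tau_i|\xi_i|\geq0.836/3.34$. Therefore
$$\frac{0.836}{3.34}\bigl(\|H\|_2^2-\|H\|_1^2\bigr)\leq\frac p4\|H\|_2^2.$$
Since $4\cdot0.836/3.34=1.0011\ldots>p$, it follows that $\|H\|_2\leq C\|H\|_1$ with an absolute constant. Letting $\varepsilon\to0$, we see that $B$ is a $\Lambda(p)$ set. Hence $1.001\leq\beta<2$, which gives (B1) and completes the proof. \qed

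\end{document}
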